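\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\R}{\mathbb R}
\newcommand{\tM}{\widetilde M}

\begin{document}

\title[Disjoint data without spectral bounds]{Disjoint data inverse problem without spectral bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether waves produced in an open set $\cS$ and recorded in a disjoint open set $\cR$ determine a closed Riemannian manifold. This is false in general, and it is known to be true under lower bounds for the eigenfunctions. We prove uniqueness theorems that need no such bound. In dimension at least three, an explicit open and dense condition on the curvature implies that any two sufficiently close open sets, however small, determine the manifold. If the condition holds at one point only, the same is true near that point, whatever the rest of the manifold is. In every dimension, a gap that is small relative to the size of $\cS$ is enough unless there is a separating totally geodesic hypersurface. On the projective plane, any two open sets determine any metric. On the two-sphere we characterize the pairs of sets with disjoint closures that determine every metric of a conformal class.
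\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $(M,g)$ is a smooth, connected, closed Riemannian manifold of dimension $n\ge2$, and $\cS,\cR\subset M$ are non-empty open sets. Write $u^f$ for the solution of
\[
\begin{cases}
(\partial_t^2-\Delta_g)u=f & \text{in }(0,\infty)\times M,\\
u|_{t=0}=\partial_tu|_{t=0}=0 & \text{in }M.
\end{cases}
\]
The measurements are described by the source-to-solution operator
\[
\Lambda_{\cS,\cR}f=u^f|_{(0,\infty)\times\cR},\qquad f\in C_0^\infty((0,\infty)\times\cS).
\]
A second connected closed manifold $(\tM,\tilde g)$ has the \emph{same data} if there are Riemannian isometries $\Phi$ and $\Psi$ from $\cS$ and $\cR$ onto open subsets of $\tM$ such that
\begin{equation}\label{same}
\Lambda_{\cS,\cR}=\Psi^*\widetilde\Lambda_{\Phi(\cS),\Psi(\cR)}\Phi_*.
\end{equation}
We say that $\Lambda_{\cS,\cR}$ \emph{determines} $(M,g)$ if \eqref{same} always implies that $\Phi$ and $\Psi$ are restrictions of one isometry $M\to\tM$. No hypothesis is placed on $\tM$.

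For $\cS=\cR$, uniqueness up to isometry was proved in \cite{HLOS} by the boundary control method \cite{Be,BK,KKL}. For measurements on a boundary, Lassas and Oksanen proved uniqueness when the two sets touch \cite{LO10}, and for sets at a positive distance under exact controllability or the Hassell--Tao condition \cite{LO14}. On closed manifolds, Lassas, Nursultanov, Oksanen and Ylinen \cite{LNOY} showed that two manifolds with the same data are isometric if the eigenfunctions of both satisfy
\begin{equation}\label{C}
\|\phi\|_{L^2(M)}\le C_0\|\phi\|_{L^2(\cS)}. \tag{C}
\end{equation}

The closest earlier work is that of Ylinen \cite{Y}. He allows the constant in \eqref{C} to grow with the eigenvalue $\lambda$ like $\exp(C\lambda^\theta)$, $\theta<1/2$, or more generally at a rate satisfying Ingham's condition. If such a bound holds on both $\cS$ and $\cR$, he needs no assumption on $\tM$. He also proves uniqueness when the geometry is known on a connected open set meeting $\cS$ and $\cR$. Finally, he constructs non-isometric manifolds with the same data in every dimension $n\ge2$. The bound with $\theta=1/2$ always holds, so the range of exponents cannot be enlarged.

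\subsection{Main results}
We remove the eigenfunction bounds altogether in three situations. In none of them is the metric assumed to be known between $\cS$ and $\cR$.

Let $\operatorname{Rm}$ be the curvature tensor. A unit vector $\xi\in T_pM$ defines the Jacobi operators
\[
R^{(j)}_\xi:\xi^\perp\to\xi^\perp,\qquad
R^{(j)}_\xi v=(\nabla^j_{\xi,\dots,\xi}\operatorname{Rm})(v,\xi)\xi,\qquad j=0,1,2,\dots
\]
We use the following condition at a point $p$. It comes from the work of Lytchak and Petrunin on convex sets \cite{LP}.
\begin{equation}\label{G}
\parbox{0.8\textwidth}{For every unit vector $\xi\in T_pM$, the only subspaces invariant under all the operators $R^{(j)}_\xi$ are $\{0\}$ and $\xi^\perp$.}\tag{G}
\end{equation}

\begin{theorem}\label{thm_small}
Let $n\ge3$.
\begin{itemize}
\item[(i)] If \eqref{G} holds at $p$, then $p$ has a neighbourhood $W$ such that $\Lambda_{\cS,\cR}$ determines $(M,g)$ whenever $\cS$ and $\cR$ both meet $W$. Given any neighbourhood $\Omega$ of $p$, one can choose $W\subset\Omega$ depending only on $(\Omega,g|_\Omega)$.
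\item[(ii)] The metrics satisfying \eqref{G} at every point are open and dense in the $C^\infty$ topology. For each of them there is $\ell>0$ such that $\Lambda_{\cS,\cR}$ determines $(M,g)$ whenever $d(\cS,\cR)<\ell$.
\end{itemize}
\end{theorem}

Neither $W$ nor $\ell$ depends on $\cS$ and $\cR$, which may be arbitrarily small compared with the gap between them. In (i), the geometry outside $\Omega$ is arbitrary.

If one of the sets is large compared with the gap, we need neither \eqref{G} nor $n\ge3$. By a \emph{wall} we mean a closed embedded totally geodesic hypersurface, possibly disconnected, whose complement is disconnected.

\begin{theorem}\label{thm_ball}
Let $\mathcal K$ be a compact set of unit tangent vectors of $M$, none of which is normal to a wall. There is $\varepsilon>0$ such that $\Lambda_{\cS,\cR}$ determines $(M,g)$ whenever
\[
B\big(\exp_r(\rho\nu),(1-\varepsilon)\rho\big)\subset\cS
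\]
for some $r\in\cR$, $\nu\in\mathcal K\cap T_rM$ and $0<\rho\le\operatorname{diam}M$.
\end{theorem}

If $M$ has no wall, $\mathcal K$ can be the whole unit tangent bundle.

On surfaces of positive Euler characteristic the sets need not be close. A metric on the two-sphere is conformal to a round one, and by circles we mean the circles of that round metric.

\begin{theorem}\label{thm_surface}
\leavevmode
\begin{itemize}
\item[(i)] If $M=\mathbb{RP}^2$, then $\Lambda_{\cS,\cR}$ determines $(M,g)$ for all $g$, $\cS$ and $\cR$.
\item[(ii)] Fix a conformal class on $M=\mathbb S^2$, and let $\overline\cS\cap\overline\cR=\emptyset$. Then $\Lambda_{\cS,\cR}$ determines $(M,g)$ for every $g$ in the class if and only if no circle has $\overline\cS$ and $\overline\cR$ strictly on opposite sides.
\end{itemize}
\end{theorem}

Part (i) is the theorem of \cite{LNOY} for $\mathbb{RP}^2$ with \eqref{C} deleted. The bounds of \cite{LNOY,Y} fail already for the round metric, since $\operatorname{Re}(x_1+ix_2)^{2m}$ is exponentially small away from $\{x_3=0\}$. In the examples for the ``only if'' part of (ii), the two spheres are isometric, but no isometry extends $\Phi$ and $\Psi$.

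Theorems \ref{thm_small} and \ref{thm_ball} rest on a result valid for all $M$, $\cS$ and $\cR$: the data determine the shadow that each set casts when lit from the other. Call a pair $(U,V)$ of open sets \emph{saturated} if, for every minimizing geodesic $\gamma:[0,l]\to M$ and every $t_0\in[0,l)$,
\begin{equation}\label{sat}
\gamma(0)\in U,\ \gamma(t_0)\in V\quad\Longrightarrow\quad\gamma([t_0,l))\subset V,
\end{equation}
and the same holds with $U$ and $V$ exchanged.

\begin{theorem}\label{thm_shadow}
Assume \eqref{same}. There is a saturated pair $U\supset\cS$, $V\supset\cR$ such that $\Phi$ and $\Psi$ extend to isometries from $U$ and $V$ onto a saturated pair in $\tM$, and \eqref{same} holds with $(U,V)$ in place of $(\cS,\cR)$. If $U\cap V\ne\emptyset$, then $U=V=M$ and $\Phi=\Psi$ is an isometry onto $\tM$.
\end{theorem}

In particular, one may apply the theorem of \cite{Y} to $(U,V)$. Condition \eqref{C} and its weaker forms are therefore needed only on the sets obtained from $\cS$ and $\cR$ by repeatedly adding shadows.

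The examples in \cite{Y} show that some hypothesis is necessary in general. We do not know whether Theorem \ref{thm_small}(i) holds without \eqref{G}, and we do not classify the cases of non-uniqueness for distant sets.

\subsection{Outline of the paper}
Section \ref{sec_G} turns \eqref{G} into a statement about Jacobi fields. Section \ref{sec_shadow} proves Theorem \ref{thm_shadow}. Its tools are those of the boundary control method. The new point is to use pairs of waves whose supports overlap only where the metric is already known, so that the norm of a wave is never needed. In Section \ref{sec_near} we show that the shadows of nearby sets grow until they meet, which gives Theorems \ref{thm_small} and \ref{thm_ball}. Section \ref{sec_surface} proves Theorem \ref{thm_surface} using harmonic functions.

\section{Curvature: Condition \eqref{G}}\label{sec_G}

The metrics violating \eqref{G} somewhere form a closed set, because the pairs consisting of a unit vector $\xi$ and a non-trivial proper subspace of $\xi^\perp$ form a compact space. By \cite[Section 3 and Appendix A]{LP}, for large $k$ the $k$-jets of metrics for which $R^{(0)}_\xi,\dots,R^{(k-2)}_\xi$ preserve such a subspace, for some $\xi$, form a semialgebraic set of codimension greater than $n$. By Thom's transversality theorem, a dense set of metrics avoids these jets. This proves the first sentence of Theorem \ref{thm_small}(ii).

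Fix a unit vector $\xi\in T_pM$ and $L>0$ such that $\gamma(t)=\exp_p(t\xi)$ has no pair of conjugate points on $[-L,L]$. Identify the normal spaces of $\gamma$ with $\xi^\perp$ by parallel transport. Let $J$ and $K$ be the matrix solutions of the Jacobi equation $Y''+R(t)Y=0$ with
\[
J(0)=0,\quad J'(0)=I,\qquad K(0)=I,\quad K'(0)=0.
\]
For $t\ne0$ set $N=J^{-1}K$. The Wronskian identities $J^TJ'=(J')^TJ$ and $J^TK'-(J')^TK=-I$ give
\begin{equation}\label{N}
N'=-(J^TJ)^{-1}.
\end{equation}
Also $N(t)=t^{-1}I+O(t)$ as $t\to0$. For $0<a<c\le L$ and $0<b\le L$, define
\begin{equation}\label{Q}
Q_{a,b,c}=\big(N(-c)-N(-a)\big)\big(N(b)-N(-a)\big)^{-1}.
\end{equation}
The inverse exists: if $N(b)\beta=N(-a)\beta$, then the Jacobi field $K(t)\beta-J(t)N(b)\beta$ vanishes at $b$ and $-a$, so $\beta=0$.

The next lemma is modelled on the key lemma of \cite{LP}, where an invariant subspace is likewise found in the tangent cone of a convex set.

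\begin{lemma}\label{lem_X}
Let $n\ge3$ and assume \eqref{G} at $p$. Let $X\subset\xi^\perp$ be a closed set with at least two points such that, for all $a,b,c$ as above,
\begin{equation}\label{inv}
v_1+Q_{a,b,c}(v_2-v_1)\in X\qquad\text{for all }v_1,v_2\in X.
\end{equation}
Then $X=\xi^\perp$.
\end{lemma}

\begin{proof}
We first show that a subspace $E$ invariant under all $Q_{a,b,c}$ is $\{0\}$ or $\xi^\perp$. As $b\to0$, we have $b^{-1}Q_{a,b,c}\to N(-c)-N(-a)$. Differentiating in $c$ and using \eqref{N}, we see that $A=J^TJ$ preserves $E$ for $-L<t<0$. So does $\frac12A^{-1}A'=J^{-1}J'$. Thus $J'(t)E\subset J(t)E$, and the subspace $J(t)E$ is constant on $(-L,0)$. It equals $E$ because $t^{-1}J(t)\to I$. Hence $R(t)=-J''J^{-1}$ preserves $E$ on this interval. So do its derivatives at $t=0$, which are the operators $R_\xi^{(j)}$. Now \eqref{G} applies.

Since $Q_{a,a,2a}\to\frac14I$ as $a\to0$, the closed set $X$ contains $\frac34v_1+\frac14v_2$ whenever it contains $v_1$ and $v_2$. It is therefore convex. The span of $X-X$ is non-zero and invariant, so it is $\xi^\perp$, and $X$ has an interior point.

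Suppose that $X\ne\xi^\perp$, and let $v_0$ be a boundary point nearest to that interior point. The tangent cone $H=\overline{\bigcup_{t>0}t(X-v_0)}$ is then a half-space of $\xi^\perp$. It inherits \eqref{inv}, and taking $v_1=0$ gives $Q_{a,b,c}H\subset H$. So the hyperplane $H\cap(-H)$ is invariant. Its dimension is $n-2\ge1$, a contradiction.
\end{proof}

\section{Continuation of the data along geodesics}\label{sec_shadow}

In this section we assume \eqref{same}. Objects on $\tM$ carry a tilde.

\subsection{Maximal extensions and Blagovestchenskii's identity}
Let $C(t)=\cos(t\sqrt{-\Delta_g})$ and $E_\lambda=\ker(\Delta_g+\lambda)$. Let $e_\lambda(x,y)$ be the kernel of the orthogonal projection onto $E_\lambda$. By Duhamel's formula, \eqref{same} says that
\[
(C(t)f,h)=(\widetilde C(t)\Phi_*f,\Psi_*h),\qquad t\in\R,\ f\in C_0^\infty(\cS),\ h\in C_0^\infty(\cR).
\]
Both sides are absolutely convergent cosine series, so this is equivalent to
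\begin{equation}\label{kernels}
e_\lambda(x,y)=\tilde e_\lambda(\Phi x,\Psi y),\qquad\lambda\ge0,
\end{equation}
for $x\in\cS$ and $y\in\cR$.

We use the matching maps between eigenspaces from \cite[Section 2]{Y}. By elliptic unique continuation, restriction to a non-empty open set is injective on $E_\lambda$. Equivalently, the functions $e_\lambda(\cdot,y)$ with $y$ in that set span $E_\lambda$. By \eqref{kernels}, there are thus unique linear isomorphisms $T_\cS,T_\cR:E_\lambda\to\widetilde E_\lambda$ with
\[
(T_\cS\phi)\circ\Phi=\phi|_\cS,\qquad(T_\cR\phi)\circ\Psi=\phi|_\cR.
\]
They satisfy $T_\cS e_\lambda(\cdot,y)=\tilde e_\lambda(\cdot,\Psi y)$ for $y\in\cR$, and $T_\cR e_\lambda(\cdot,x)=\tilde e_\lambda(\cdot,\Phi x)$ for $x\in\cS$. Testing on these spanning sets gives
\begin{equation}\label{dual}
(T_\cS\phi,T_\cR\psi)=(\phi,\psi),\qquad\phi,\psi\in E_\lambda.
\end{equation}

Consider all local isometries $F$ from open subsets of $M$ to $\tM$ such that $(T_\cS\phi)\circ F=\phi$ for every eigenfunction $\phi$. Eigenfunctions separate points on both manifolds. Hence these maps agree on overlaps and glue to an injective local isometry extending $\Phi$. We denote it by $\Phi:U\to\tM$. In the same way, $T_\cR$ defines $\Psi:V\to\tM$. These are the sets in Theorem \ref{thm_shadow}. Elliptic unique continuation gives the following property, and its analogue for $U$.
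\begin{equation}\label{ext}
\parbox{0.8\textwidth}{If $O$ is open and connected, and a local isometry $O\to\tM$ agrees with $\Psi$ on a non-empty open subset of $O\cap V$, then $O\subset V$.}
\end{equation}

For $x\in U$ and $\phi\in E_\lambda$, \eqref{dual} gives
\[
(T_\cS\phi,\tilde e_\lambda(\cdot,\Phi x))=\phi(x)=(T_\cS\phi,T_\cR e_\lambda(\cdot,x)).
\]
Thus $T_\cR e_\lambda(\cdot,x)=\tilde e_\lambda(\cdot,\Phi x)$. Evaluating at $\Psi y$ shows that \eqref{kernels} holds on $U\times V$. So \eqref{same} holds for $(U,V)$, and for $f\in C_0^\infty(U)$ and $h\in C_0^\infty(V)$ we have
\begin{align}
C(t)f&=\Psi^*\widetilde C(t)\Phi_*f\quad\text{on }V,\label{waves}\\
(C(t')f,C(t)h)&=(\widetilde C(t')\Phi_*f,\widetilde C(t)\Psi_*h).\label{blago}
\end{align}
The second formula is Blagovestchenskii's identity. It follows from the first and
\begin{equation}\label{cos}
2C(t)C(t')=C(t+t')+C(t-t').
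\end{equation}

\subsection{Approximate controllability}
We use Tataru's unique continuation theorem \cite{T} in the following standard form; see also \cite{KKL}.

\begin{theorem}\label{tataru}
Let $O\subset O'\subset M$ be open. Let $w\in C^\infty(\R\times O')$ solve $(\partial_t^2-\Delta_g)w=0$ and vanish on $(-a,a)\times O$. If $y$ is joined to $O$ by a path of length $l$ in $O'$, then $w(t,y)=0$ for $|t|<a-l$.
\end{theorem}

Write $M(O,a)=\{x:d(x,O)<a\}$. The following consequence is well known.

\begin{lemma}\label{lem_dense}
The functions $C(t)f$ with $|t|<a$ and $f\in C_0^\infty(O)$ span a dense subspace of $L^2(M(O,a))$.
\end{lemma}

\begin{proof}
They belong to this space by finite speed of propagation. If $\psi$ is orthogonal to all of them, then $C(t)\psi$ vanishes on $(-a,a)\times O$. Mollify in time and apply Theorem \ref{tataru} to get $\psi=0$ on $M(O,a)$.
\end{proof}

By this lemma, the distance between open sets $O$ and $O'$ is the infimum of those $t\ge0$ for which $(C(t)f,h)\neq0$ for some $f\in C_0^\infty(O)$ and $h\in C_0^\infty(O')$. Using \eqref{waves} and shrinking the sets to points, we obtain
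\begin{equation}\label{dist}
d(x,y)=\tilde d(\Phi x,\Psi y),\qquad x\in U,\ y\in V.
\end{equation}

The next lemma is the usual local step of the boundary control method; compare \cite{KKL,HLOS}.

\begin{lemma}\label{lem_local}
Let $r\in V$, and let $2a>0$ be smaller than the injectivity radii of $M$ and $\tM$. Suppose that $r$ has a neighbourhood $O\subset V$ such that
\[
C(t)h=\Psi^*\widetilde C(t)\Psi_*h\quad\text{on }O,\qquad|t|<4a,\ h\in C_0^\infty(O).
\]
Then $B(r,a)\subset V$.
\end{lemma}

\begin{proof}
We may take $O$ to be a ball about $r$ of radius less than $a/2$. By \eqref{cos}, the assignment $C(t)h\mapsto\widetilde C(t)\Psi_*h$, $|t|<2a$, preserves inner products. By Lemma \ref{lem_dense} it extends to a unitary map
\[
L^2(M(O,2a))\to L^2(\tM(\Psi O,2a)).
\]
Apply the same lemma to small balls about $y\in O$. It shows that this map sends $L^2(B(y,b))$ onto $L^2(\widetilde B(\Psi y,b))$ for $0<b\le2a$. So it intertwines the multiplications by the indicator functions of these balls.

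Fix $x\in B(r,a)$. For $y_1,\dots,y_m\in O$ and small $\delta>0$, the shells
\[
B(y_i,d(y_i,x)+\delta)\setminus B(y_i,d(y_i,x)-\delta)
\]
all contain a neighbourhood of $x$. The product of their indicator functions is non-zero, so the corresponding shells in $\tM$ also intersect. By compactness there is $\tilde x\in\tM$ with $\tilde d(\Psi y,\tilde x)=d(y,x)$ for all $y\in O$. Squaring and differentiating at $y=r$ gives
\[
\tilde x=F(x),\qquad F=\widetilde{\exp}_{\Psi r}\circ d\Psi_r\circ\exp_r^{-1}.
\]

Thus the diffeomorphism $F$ satisfies $\tilde d(\Psi y,F(x))=d(y,x)$ on $O\times B(r,a)$. For fixed $x$, the differentials at $x$ of the functions $d(y,\cdot)$, $y\in O\setminus\{x\}$, fill an open subset of the unit cosphere of $g$. They also have unit length for $F^*\tilde g$. Hence $F^*\tilde g=g$. Since $F=\Psi$ on $O$, the claim follows from \eqref{ext}.
\end{proof}

\subsection{Continuation into the shadow}

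\begin{proposition}\label{prop_sat}
The pair $(U,V)$ is saturated.
\end{proposition}

\begin{proof}
By symmetry it is enough to prove \eqref{sat}. Let $\gamma$ have unit speed. As $V$ is open, we may assume $t_0>0$. Suppose that $t_1\in(t_0,l)$ is the first time after $t_0$ at which $\gamma$ is not in $V$. Put
\[
s=\gamma(0),\qquad y=\gamma(t_0),\qquad x=\gamma(t_1),\qquad b=t_1-t_0.
\]
The curve $\Psi\circ\gamma$ is a unit speed geodesic on $[t_0,t_1)$. Let $\tilde x$ be its limit at $t_1$.

By \eqref{dist} and continuity, $\tilde d(\Phi s',\tilde x)=d(s',x)$ for $s'\in U$. The right-hand side is smooth at $s'=s$, because $\gamma$ minimizes beyond $x$. Hence $\tilde d(\cdot,\tilde x)$ is differentiable at $\Phi s$, and only one minimizing geodesic joins $\Phi s$ to $\tilde x$. Its length is $t_1$. It passes through $\Psi y$, since $\tilde d(\Phi s,\Psi y)=t_0$ and $\tilde d(\Psi y,\tilde x)\le b$. So the closed balls of radii $t_0$ and $b$ about $\Phi s$ and $\tilde x$ meet only at $\Psi y$. Likewise, those about $s$ and $x$ meet only at $y$. By compactness, for small $\varepsilon>0$,
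\begin{equation}\label{lens}
\begin{split}
B(s,t_0+\varepsilon)\cap B(x,b+5\varepsilon)&\subset V,\\
\widetilde B(\Phi s,t_0+\varepsilon)\cap\widetilde B(\tilde x,b+5\varepsilon)&\subset\Psi(V).
\end{split}
\end{equation}
We also take $2\varepsilon$ smaller than $b$ and both injectivity radii.

Let $r=\gamma(t_1-\varepsilon/2)$. Choose $0<\rho<\varepsilon/2$ with $B(s,\rho)\subset U$ and $O:=B(r,\rho)\subset V$. For $h\in C_0^\infty(O)$, the function
\[
w(t)=C(t)h-\Psi^*\widetilde C(t)\Psi_*h
\]
is a smooth solution of the wave equation on $\R\times V$, and $w(t)\in L^2(V)$.

Let $f\in C_0^\infty(B(s,\rho))$, $|t'|<t_0$ and $|t|<b+4\varepsilon$. By finite speed of propagation and \eqref{lens}, the integrands on the two sides of \eqref{blago} are supported in $V$ and $\Psi(V)$, respectively. Pull the second one back by $\Psi$ and use \eqref{waves}. This gives
\[
\int_V\big(C(t')f\big)\,w(t)\,dV_g=0.
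\]
By Lemma \ref{lem_dense}, $w(t)=0$ on $V\cap B(s,t_0+\rho)$ for $|t|<b+4\varepsilon$. This set is a neighbourhood of $y$.

Every point of $O$ is joined to $y$ by a path in $V$ of length less than $b$. Theorem \ref{tataru} therefore gives $w=0$ on $(-4\varepsilon,4\varepsilon)\times O$. By Lemma \ref{lem_local}, $B(r,\varepsilon)\subset V$. This ball contains $x$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_shadow}]
If the two manifolds are exchanged, the maximal sets become $\Phi(U)$ and $\Psi(V)$. So this pair is saturated as well, and only the last assertion remains. If $x\in U\cap V$, then \eqref{sat} with $t_0=0$ shows that $U\cap V$ contains the ball about $x$ whose radius is the injectivity radius of $M$. Since $M$ is connected, $U=V=M$. Taking $x=y$ in \eqref{dist} gives $\Phi=\Psi$. This injective local isometry has open and closed image, so it is an isometry onto $\tM$.
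\end{proof}

\section{Reconstruction of the manifold from nearby sets}\label{sec_near}

By Theorem \ref{thm_shadow}, if $\Lambda_{\cS,\cR}$ does not determine $(M,g)$, then $\cS$ and $\cR$ lie in a disjoint saturated pair. We now rule out such pairs by geometric arguments.

\subsection{Arbitrarily small sets}
Choose $L>0$ so that $B(p,40L)\subset\Omega$ is a normal ball and $B=B(p,10L)$ is convex, with every geodesic segment in $B$ minimizing in $B(p,40L)$. Such segments then minimize in $M$, regardless of the geometry outside $\Omega$. They can also be prolonged slightly in $B$. Hence the intersections with $B$ of a saturated pair have the following property.
\begin{equation}\label{locsat}
\parbox{0.8\textwidth}{A geodesic segment in $B$ that starts in one of the two sets and meets the other stays in the latter from then on.}
\end{equation}

\begin{proposition}\label{prop_grow}
Let $n\ge3$ and assume \eqref{G} at $p$. There is a neighbourhood $W\subset B$ of $p$ such that any open sets $U,V\subset B$ that satisfy \eqref{locsat} and both meet $W$ intersect.
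\end{proposition}

\begin{proof}
Otherwise there are disjoint pairs $U_k,V_k$ satisfying \eqref{locsat}, and points $s_k\in U_k$, $r_k\in V_k$ tending to $p$. We shall construct a set that contradicts Lemma \ref{lem_X}.

\emph{Step 1: the cones.} Use a smooth orthonormal frame to identify the tangent spaces over $B$ with $\R^n$. For $x\neq y$ in $B$, let $\omega(x,y)\in\mathbb S^{n-1}$ be the initial direction of the segment from $x$ to $y$. Put $\xi_k=-\omega(r_k,s_k)$ and
\[
A_k=\{\theta\in\mathbb S^{n-1}:\exp_{r_k}(t\theta)\in V_k\text{ for }0\le t\le L\}.
\]
This set is open, and it contains $\xi_k$ by \eqref{locsat}. It misses a neighbourhood of $-\xi_k$, since geodesics in those directions meet $U_k$. Let $\Gamma_k$ be the component of $A_k$ containing $\xi_k$. We may assume that $\xi_k\to\xi_\infty$.

\emph{Step 2: an operation preserving the cones.} Fix $0<a<c\le L$ and $0<b\le L$. For $s,r\in B(p,a/4)$ and $\theta_1,\theta_2\in\mathbb S^{n-1}$, set
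\begin{gather*}
x=\exp_s\big(-a\,\omega(s,\exp_r(L\theta_1))\big),\qquad y=\exp_r(b\theta_2),\\
z=\exp_y\Big(\frac{b+c}{b+a}\exp_y^{-1}x\Big),\qquad F_{s,r}(\theta_1,\theta_2)=-\omega(r,z).
\end{gather*}
The last expression is defined when $z\ne r$. The segment from $y$ to $z$ has length at most $3L$, so all segments involved lie in $B$.

Write $F_k=F_{s_k,r_k}$ for large $k$, and let $\theta_1,\theta_2\in A_k$. We apply \eqref{locsat} three times. The segment from $\exp_{r_k}(L\theta_1)\in V_k$ through $s_k$ gives $x\in U_k$. The segment from $y\in V_k$ through $x$ gives $z\in U_k$. In particular $z\ne r_k$, and the segment from $z$ through $r_k$ gives $F_k(\theta_1,\theta_2)\in A_k$.

If $\theta_1=\theta_2=\pm\xi_k$, all the points lie on the geodesic through $s_k$ and $r_k$. Since $d(s_k,r_k)<a$, the points $y$ and $z$ are on opposite sides of $r_k$. This gives the first formula below, and the second follows because $\Gamma_k\times\Gamma_k$ is connected:
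\begin{equation}\label{Fk}
F_k(\pm\xi_k,\pm\xi_k)=\pm\xi_k,\qquad F_k(\Gamma_k\times\Gamma_k)\subset\Gamma_k.
\end{equation}

\emph{Step 3: linearization.} Let $\xi$ be any unit vector and $\gamma(t)=\exp_p(t\xi)$. At $(s,r,\theta_1,\theta_2)=(p,p,\xi,\xi)$ we have $x=\gamma(-a)$, $y=\gamma(b)$ and $z=\gamma(-c)$. The construction is smooth in all variables near this point. Thus $F_{p,p}(\xi,\xi)=\xi$, and $F_k\to F_{p,p}$ in $C^1$ near $(\xi,\xi)$.

Keep $s=r=p$ and vary $\theta_1,\theta_2$ with velocities $v_1,v_2\in\xi^\perp$. The geodesic through $y$ and $x$ varies by the normal Jacobi field $Y=J\alpha+K\beta$ with $Y(-a)=J(-a)v_1$ and $Y(b)=J(b)v_2$. That is,
\[
v_1=\alpha+N(-a)\beta,\qquad v_2=\alpha+N(b)\beta.
\]
The velocity of $z$ is $Y(-c)$, so that of $F_{p,p}$ is $J(-c)^{-1}Y(-c)=\alpha+N(-c)\beta$. By \eqref{Q}, the differential at $(\xi,\xi)$ is
\begin{equation}\label{dF}
dF_{p,p}(v_1,v_2)=v_1+Q_{a,b,c}(v_2-v_1).
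\end{equation}

\emph{Step 4: blow-up.} Limits of sets are taken in the sense of Kuratowski, after passing to subsequences. One of three cases occurs.

\emph{Case 1:} $\delta_k:=\sup_{\theta\in\Gamma_k}|\theta-\xi_k|\to0$ along a subsequence. Here $\delta_k>0$, since $\Gamma_k$ is open. Let $\xi=\xi_\infty$ and $X=\lim\delta_k^{-1}(\Gamma_k-\xi_k)$. This is a closed subset of the unit ball of $\xi^\perp$, containing $0$ and a unit vector. Given $v_1,v_2\in X$, choose $\theta_{i,k}=\xi_k+\delta_k(v_i+o(1))$ in $\Gamma_k$. By \eqref{Fk}, \eqref{dF} and the $C^1$ convergence,
\[
F_k(\theta_{1,k},\theta_{2,k})=\xi_k+\delta_k\big(v_1+Q_{a,b,c}(v_2-v_1)+o(1)\big)\in\Gamma_k.
\]
The set $X$ does not depend on $a,b,c$, so it satisfies \eqref{inv} for all of them.

\emph{Case 2:} $\delta_k:=\inf_{\theta\in\Gamma_k}|\theta+\xi_k|\to0$ along a subsequence. Here $\delta_k>0$ by Step 1. Let $\xi=-\xi_\infty$ and $X=\lim\delta_k^{-1}(\Gamma_k+\xi_k)\subset\xi^\perp$. The same argument, at the fixed point $-\xi_k$, gives \eqref{inv}. We have $0\notin X$. Since $\Gamma_k$ is connected and contains $\xi_k$, the set $X$ has points of norms $2$ and $3$.

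\emph{Case 3:} both quantities are bounded away from zero. Then $\Gamma=\lim\Gamma_k$ is compact and connected, has more than one point, and does not contain $-\xi_\infty$. By \eqref{Fk}, $F_{p,p}(\theta_1,\theta_2)\in\Gamma$ whenever $\theta_1,\theta_2\in\Gamma$ are close enough. Let $\xi$ be a point of $\Gamma$ nearest to $-\xi_\infty$, so that $\xi\ne\pm\xi_\infty$. Put $X=\lim_{j\to\infty}j(\Gamma-\xi)$. It satisfies \eqref{inv} by \eqref{dF}. It contains $0$ and, by connectedness of $\Gamma$, a unit vector. By the choice of $\xi$, it lies in the half-space $\{v\in\xi^\perp:v\cdot\xi_\infty\ge0\}$.

In each case $X$ is a closed proper subset of $\xi^\perp$ with at least two points that satisfies \eqref{inv}. This contradicts Lemma \ref{lem_X}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_small}]
Part (i) follows from Theorem \ref{thm_shadow} and Proposition \ref{prop_grow}, which involves only $(B,g|_B)$. For (ii), let $\ell$ be a Lebesgue number of the cover of $M$ by the sets $W$.
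\end{proof}

\subsection{Sets with a small relative gap}

\begin{proof}[Proof of Theorem \ref{thm_ball}]
Suppose that the claim fails. Then there are $\varepsilon_k\to0$, disjoint saturated pairs $(U_k,V_k)$, points $r_k\in V_k$, vectors $\nu_k\in\mathcal K\cap T_{r_k}M$ and bounded $\rho_k>0$ with
\begin{equation}\label{ball}
B\big(\exp_{r_k}(\rho_k\nu_k),(1-\varepsilon_k)\rho_k\big)\subset U_k.
\end{equation}
By the triangle inequality, replacing $(\rho_k,\varepsilon_k)$ by $(\sqrt{\varepsilon_k}\rho_k,\sqrt{\varepsilon_k})$ shrinks this ball. So we may assume that $\rho_k\to0$, $r_k\to p$ and $\nu_k\to\nu\in\mathcal K$. Let $t_c(\theta)$ be the cut distance in the unit direction $\theta$, a continuous function on the unit tangent bundle. Set
\[
H_\pm=\{\exp_p(t\theta):|\theta|=1,\ \pm\langle\theta,\nu\rangle>0,\ 0<t<t_c(\theta)\}.
\]
These sets are open and disjoint, and their union is dense in $M$.

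Let $x=\exp_p(t\theta)\in H_\pm$ and $\kappa=\langle\theta,\nu\rangle$. Let $\gamma_k$ be the unit speed geodesic with $\gamma_k(0)=r_k$ that extends the shortest path from $r_k$ to $x$. Then $\dot\gamma_k(0)\to\theta$, and there is $\delta>0$ such that $\gamma_k$ minimizes on $[-\delta,t+\delta]$ for large $k$. Moreover,
\[
\rho_k^{-1}d\big(\gamma_k(\kappa\rho_k),\exp_{r_k}(\rho_k\nu_k)\big)\to|\kappa\theta-\nu|=\sqrt{1-\kappa^2}<1.
\]
By \eqref{ball}, $\gamma_k(\kappa\rho_k)\in U_k$ for large $k$. Saturation now gives $x\in U_k$ if $\kappa>0$, and $x\in V_k$ if $\kappa<0$. Thus each point of $H_+$ is eventually in $U_k$, and each point of $H_-$ is eventually in $V_k$.

Let $B$ be any small convex ball in $M$. A segment with both ends in $H_+\cap B$ cannot meet $H_-$, since \eqref{locsat} would put an endpoint in $U_k\cap V_k$ for large $k$. The union of these segments is open, so it lies in $M\setminus\overline{H_-}\subset\overline{H_+}$. Passing to limits, we see that $\overline{H_+}\cap B$ is convex. The same holds for $\overline{H_-}\cap B$.

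Let $\Sigma=\overline{H_+}\cap\overline{H_-}$, and centre $B$ at $x\in\Sigma$. Then $x$ is a boundary point of both convex sets, so each has a supporting half-space at $x$ \cite[Section 1]{CG}. In normal coordinates at $x$, each therefore lies in a closed half of $B$. Since they cover $B$, they are complementary closed halves. Hence $\Sigma\cap B$ is a smooth hypersurface. It is convex, and so totally geodesic.

The complement of $\Sigma$ is the disjoint union of the non-empty open sets $M\setminus\overline{H_\pm}$. Thus $\Sigma$ is a wall. Near $p$ it coincides with the image under $\exp_p$ of a small ball in $\nu^\perp$. So $\nu\in\mathcal K$ is normal to a wall, a contradiction.
\end{proof}

\section{The projective plane and the sphere}\label{sec_surface}

Let $M$ be $\mathbb{RP}^2$ or $\mathbb S^2$, and assume \eqref{same}. By Theorem \ref{thm_shadow} we may suppose that $\cS\cap\cR=\emptyset$. If $M=\mathbb{RP}^2$, we also shrink $\cS$ and $\cR$ to small discs. This changes neither $T_\cS$ and $T_\cR$ nor the maximal extensions of $\Phi$ and $\Psi$, so it does not weaken the conclusion.

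\subsection{Recovery of the conformal structure}
The isomorphisms $T_\cS$ show that $M$ and $\tM$ are isospectral. They therefore have the same Euler characteristic \cite{MS}, which is $1$ or $2$, and are diffeomorphic. By uniformization we may assume that $\tM=M$ and that $g$ and $\tilde g$ are conformal to the round metric. We use a stereographic coordinate, in which the antipodal map is $\tau(z)=-1/\bar z$.

Let $G=\sum_{\lambda>0}\lambda^{-1}e_\lambda$ be the Green's function. By \eqref{kernels}, $G(z,w)=\widetilde G(\Phi z,\Psi w)$ on $\cS\times\cR$. Up to adding a function of $z$ and a function of $w$, both $-4\pi G$ and $-4\pi\widetilde G$ equal
\[
\log|z-w|^2\ \text{ on }\mathbb S^2,\qquad\log|z-w|^2+\log|1+z\bar w|^2\ \text{ on }\mathbb{RP}^2.
\]

The maps $\Phi$ and $\Psi$ are conformal. On $\mathbb{RP}^2$ we choose their lifts to be holomorphic, composing with $\tau$ if necessary. On $\mathbb S^2$, one of them cannot be holomorphic near $z$ while the other is antiholomorphic near $w$, since then $\partial_z\partial_wG$ would vanish. After a reflection, both are holomorphic in this case too. Applying $\partial_z\partial_w$ gives
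\[
\frac{\Phi'(z)\Psi'(w)}{(\Phi(z)-\Psi(w))^2}=\frac1{(z-w)^2}.
\]
Integrating in one variable at a time shows that $\Phi$ and $\Psi$ are M\"obius maps on any two small discs in $\cS$ and $\cR$. For these M\"obius maps the identity holds for all $z,w$, and the pole at $z=w$ forces them to coincide. So $\Phi$ and $\Psi$ are restrictions of a single M\"obius map.

On $\mathbb{RP}^2$ we also apply $\partial_z\partial_{\bar w}$, continue analytically and put $w=z$. This gives $|\Phi'(z)|/(1+|\Phi(z)|^2)=1/(1+|z|^2)$. The M\"obius map is thus a rotation, and it descends to $\mathbb{RP}^2$.

Pulling back $\tilde g$, we may assume in both cases that $\Phi$ and $\Psi$ are the identity and that $\tilde g$ is conformal to $g$. Write $dV_g-dV_{\tilde g}=q\,dA$, where $dA$ is the round area. Then $q=0$ on $\cS\cup\cR$, and we must show that $q=0$ everywhere.

\subsection{Recovery of the conformal factor}
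In the case of $\mathbb{RP}^2$, we keep the notation $q$, $\cS$, $\cR$ for the lift of $q$ and the full preimages of the two sets in $\mathbb S^2$.

\begin{lemma}\label{lem_rational}
If $F$ and $H$ are rational functions with poles in $\cS$ and $\cR$, respectively, then
\begin{equation}\label{FH}
\int_{\mathbb S^2}qF\overline H\,dA=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $u,v\in C^\infty(M)$ be harmonic outside compact subsets of $\cS$ and $\cR$, respectively. The functions $f=-\Delta u$ and $h=-\Delta v$ are the same for both metrics. We have $Gf=u-m(u)$, where $m$ is the mean with respect to $dV_g$. Since $Gf=\widetilde Gf$ on $\cR$, we get $m(u)=\tilde m(u)$. Likewise $m(v)=\tilde m(v)$. The areas agree by \eqref{kernels} with $\lambda=0$. By \eqref{kernels} again,
\[
\int_M(u-m(u))(v-m(v))\,dV_g=\sum_{\lambda>0}\lambda^{-2}\iint e_\lambda(x,y)f(x)h(y)\,dV_g(x)\,dV_g(y)
\]
is the same for both metrics. Hence $\int_Mquv\,dA=0$.

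Poles in $\cS$ or $\cR$ can be cut off without changing this integral. On $\mathbb S^2$ we may thus take $u=F$ and $v=\overline H$.

On $\mathbb{RP}^2$ take $u=F+F\circ\tau$ and $v=H+H\circ\tau$. Since $q\circ\tau=q$, this gives
\[
\int_{\mathbb S^2}qFH\,dA+\int_{\mathbb S^2}qF\,(H\circ\tau)\,dA=0.
\]
The choices $H=1$ and $F=1$ show that $\int qF\,dA=\int qH\,dA=0$. By partial fractions, $FH$ is the sum of a rational function with poles in $\cS$ and one with poles in $\cR$. So the first integral vanishes, and hence so does the second. Finally, $\overline{H\circ\tau}$ is an arbitrary rational function with poles in $\tau(\cR)=\cR$.
\end{proof}

The next proof uses stationary phase at a critical point of a holomorphic phase, an idea due to Bukhgeim \cite{Bu}; see \cite{IUY} for its use with disjoint boundary data. The relation between critical points of rational functions and separating circles goes back to B\^ocher \cite{Bo}.

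\begin{lemma}\label{lem_phase}
Let $z_0\notin\overline\cS\cup\overline\cR$. If no circle through $z_0$ separates $\cS$ from $\cR$, then $q(z_0)=0$.
\end{lemma}

\begin{proof}
Choose a M\"obius coordinate $\zeta$ with $z_0=\infty$. Then $\cS$ and $\cR$ are bounded open sets that no line separates, so their open convex hulls meet. Arithmetic means of finitely many points of an open set form a dense open subset of its convex hull. Repeating points if necessary, we find $m\ge2$, $a_i\in\cS$ and $b_i\in\cR$ with $\sum_{i=1}^ma_i=\sum_{i=1}^mb_i$. Replacing $(a_1,a_2)$ by $(a_1+\delta,a_2-\delta)$ with a suitable small $\delta$, we also arrange that $\sum a_i^2\ne\sum b_i^2$. Put
\[
P(\zeta)=\prod_{i=1}^m\frac{\zeta-b_i}{\zeta-a_i}.
\]
Near $z_0$ we have $\log P=\frac12\zeta^{-2}\sum_i(a_i^2-b_i^2)+O(\zeta^{-3})$. So $z_0$ is a non-degenerate critical point of $\arg P$.

Let $F_0$ be a rational function with poles in $\cS$ and $F_0(z_0)=1$ that vanishes to high order at the other critical points of $P$ in $\operatorname{supp}q$. Taking $F=F_0P^k$ and $H=P^{-k}$ in \eqref{FH}, we get
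\[
\int_{\mathbb S^2}qF_0\,e^{2ik\arg P}\,dA=0,\qquad k\in\mathbb N.
\]
The function $P$ has no zeros or poles on $\operatorname{supp}q$. Split the integral with a cut-off near $z_0$. The part away from $z_0$ is $O(k^{-2})$ by two integrations by parts, which the zeros of $F_0$ permit. By stationary phase, the part near $z_0$ is $c_0q(z_0)k^{-1}+O(k^{-2})$ with $c_0\ne0$. Hence $q(z_0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_surface}]
(i) Both lifted sets contain a pair of antipodal points, whereas one side of any circle lies in an open hemisphere. So no circle separates them, and Lemma \ref{lem_phase} gives $q=0$.

(ii) Suppose that no circle has $\overline\cS$ and $\overline\cR$ strictly on opposite sides. Then their convex hulls in $\R^3$ have a common point. Write it as a convex combination, with positive weights, of points of $\overline\cS$, and also of points of $\overline\cR$. The plane of any circle separating $\cS$ from $\cR$ must contain all these points. There are at least three of them, because $\overline\cS\cap\overline\cR=\emptyset$. So at most one circle separates $\cS$ from $\cR$. By Lemma \ref{lem_phase}, $q$ vanishes off this circle, and by continuity it vanishes everywhere.

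Conversely, suppose that a circle strictly separates the closures. They then lie in disjoint closed discs. In a suitable M\"obius coordinate $z=e^{t+i\theta}$, we have $\cS\subset\{t<-l\}$ and $\cR\subset\{t>l\}$ for some $l>0$. We separate variables, as in \cite{DKN,Y}, and use the classical invariance of one-dimensional transmission under reflection. Let $\chi\in C_0^\infty((-l,l))$ be non-negative and not even, and put
\[
c(t)=\cosh^{-2}t+\chi(t),\qquad g=c(t)(dt^2+d\theta^2),\qquad\tilde g=c(-t)(dt^2+d\theta^2).
\]
These are smooth metrics in the given class, and they agree for $|t|>l$.

For $\mu>0$ and $m\in\mathbb Z$, let $w_\pm$ solve $w''=(m^2+\mu c)w$ with $e^{\pm|m|t}w_\pm(t)\to1$ as $t\to\pm\infty$. On the mode $e^{im\theta}$, the kernel of $(\mu-\Delta_g)^{-1}$ with respect to $c\,dt$ is
\[
\frac{w_-(t)\,w_+(t')}{w_-'w_+-w_-w_+'},\qquad t<t'.
\]
For $\tilde g$ the corresponding solutions are $\tilde w_\pm(t)=w_\mp(-t)$, so the Wronskian is the same. Also $\tilde w_-=w_-$ for $t<-l$ and $\tilde w_+=w_+$ for $t>l$, since the equations and normalizations agree there. The resolvent kernels thus agree on $\cS\times\cR$ for all $\mu>0$. Continuing in $\mu$ and taking residues gives \eqref{kernels}, and hence \eqref{same}, with $\Phi$ and $\Psi$ the identity.

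An isometry from $g$ to $\tilde g$ extending the identity on $\cS$ would be a M\"obius map, and therefore the identity. But $g\ne\tilde g$.
\end{proof}

\end{document}
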